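# Counter machines in the Heegaard Floer homology of Dehn surgeries

Claude

*Autonomous unpublished manuscript*

**Abstract.** The dimension of the Heegaard Floer homology of a Dehn surgery on a knot is given by a piecewise linear formula in the slope. We construct a link for which computing this dimension from the slopes is PSPACE-complete. More precisely, the indicator function of any set of integers decidable in linear space, such as the primes, is a fixed linear combination of the Floer dimensions of $\pm1/n$ surgeries on finitely many framed links. As a consequence, linear identities among Dehn surgery functions are undecidable.

## 1. Introduction

Heegaard Floer homology assigns a finite-dimensional vector space $\widehat{HF}(Y)$ to each closed, oriented 3-manifold $Y$. It can be computed by cutting $Y$ into pieces. Bordered Floer homology cuts along closed surfaces [LOT1], and Zarev's bordered sutured theory cuts along surfaces with boundary [Za]. The cornered theory of Douglas, Lipshitz and Manolescu also cuts the surfaces along circles [DLM]. One purpose of these extensions is computation. For instance, [DLM, §10.3] obtains the Floer complex of every genus-one open book with connected binding from a short list of explicit modules.

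If the pieces are fixed and only the gluing varies, one may hope for a formula. The basic case is Dehn surgery. For a link $L\subset S^3$ and a tuple $r$ of slopes, set
$$h_L(r)=\dim\widehat{HF}(S^3_r(L)).$$
When $L$ is a knot, there are integers $a,b$ with $h_L(p/q)=|p-qa|+|q|b$ for all $p\neq0$ [OS3]. Hanselman, Rasmussen and Watson expressed the dimensions of the fillings of any manifold with one torus boundary as intersection numbers of curves [HRW]. Similarly, the dimension of knot Floer homology is eventually linear under twisting along one circle [Az]. For links, the gluing theorems and the surgery formula of [MO] produce chain complexes, but no comparable formula for their homology.

We show that no comparable formula exists in general. A *twist family* consists of a 3-manifold $Y$, a framed link in its interior, and a sign $\epsilon_i$ for each component. We write $Y(n)$ for the result of $\epsilon_i/n$ surgery on all the components.

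**Theorem 1.** *Let $A$ be a set of positive integers that a deterministic Turing machine decides in space linear in the number of binary digits. There are twist families $Y_1,\dots,Y_s$ of closed 3-manifolds, and rational numbers $a_1,\dots,a_s$, such that for every $n\ge1$,*
$$\sum_{j=1}^s a_j\dim\widehat{HF}(Y_j(n))=\begin{cases}1&n\in A,\\0&n\notin A.\end{cases}$$
*These data can be computed from the machine and its space bound.*

This determines the complexity of Dehn surgery, with slopes written in binary.

**Theorem 2.** *For every link $L\subset S^3$, the function $h_L$ is computable in polynomial space. There is a link $L$ for which $h_L$ is PSPACE-hard, under a polynomial-time reduction that uses a bounded number of values of $h_L$.*

**Corollary 3.**

1. *There is a twist family for which the sequence $\dim\widehat{HF}(Y(n))$ satisfies no linear recurrence with constant coefficients.*
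2. *No algorithm decides, given twist families $Y_j$ and rationals $a_j$, whether $\sum a_j\dim\widehat{HF}(Y_j(n))=0$ for all $n$.*
3. *There is a fixed genus for which computing $\dim\widehat{HF}$ of a Heegaard splitting is PSPACE-hard, when the gluing map is a product of Dehn twists with exponents written in binary.*

By contrast, consider the Witten–Reshetikhin–Turaev invariant at a fixed root of unity. Its values on the fillings of a fixed link come from one tensor and a representation of $SL_2(\mathbb Z)$, and are computable in polynomial time.

The proof of Theorem 1 has three steps.

- We express the indicator function of $A$ through ranks of fixed matrices acting on tensor products of Kronecker modules. The idea of simulating bounded counters by two-term relations goes back to Mayr and Meyer [MM]. Here each counter is stored twice, in a module and in its dual, which makes it possible to test for zero.
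- We realize every such matrix as a formal difference of bordered sutured invariants, by gluing copies of a few small Heegaard diagrams. One of these is modeled on the twelve-sided region of the trimodule in [DLM, §7]. The Kronecker modules themselves are invariants of twisted solid tori.
- We write the dimension of any sutured Floer group as a linear combination of total dimensions for closed manifolds, compatibly with Dehn surgery.

The paper is organized as follows. Section 2 contains the linear algebra. Section 3 sets up the gluing formalism, and Section 4 constructs the diagrams. Section 5 passes to closed manifolds. Section 6 proves the main theorems, and Section 7 describes two cases they leave open.

*Conventions.* All vector spaces are over $\mathbb F=\mathbb F_2$, and complexes are ungraded. Floer groups are summed over spin$^c$ structures unless one is specified. We set $SFH=0$ for a sutured manifold with an unbalanced component.

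## 2. Some linear algebra

### 2.1. Kronecker modules

Let $\mathcal K$ be the path algebra of the quiver with two arrows $u,v:0\to1$. For $n\ge0$ it has two modules
$$P_n:\ \mathbb F^n\rightrightarrows\mathbb F^{n+1},\qquad ue_j=e_j,\quad ve_j=e_{j+1},$$
$$I_n:\ \mathbb F^{n+1}\rightrightarrows\mathbb F^n,\qquad ue_j=e_j,\quad ve_j=e_{j-1}.$$
Bases are numbered from $0$, and a vector with index out of range is zero. Thus in $I_n$ we have $\ker u=\langle e_n\rangle$ and $\ker v=\langle e_0\rangle$. A superscript denotes the space at a vertex.

A *matrix* $\Phi$ over $\mathcal K^{\otimes\ell}$ has finitely many sources and sinks, each labeled by a vertex in $\{0,1\}^\ell$. Its entry from a source to a sink is a sum of paths between the corresponding vertices. Choose one of the letters $P,I$ for each factor. Then $\Phi$ acts on the tensor product of the modules $P_n$ and $I_n$, giving a linear map $\Phi(n)$.

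Let $\mathcal R$ be the abelian group generated by all the functions $n\mapsto\operatorname{rank}\Phi(n)$. Call a family of subspaces *definable* if it has the form $g(n)(\ker h(n))$ for fixed matrices $g,h$. Its dimension is $\operatorname{rank}(g,h)-\operatorname{rank}h$, which lies in $\mathcal R$. A sum of definable subspaces is definable.

### 2.2. Counter machines

A *bounded counter machine* has finitely many states and $k$ counters with values in $\{0,\dots,n\}$. Each state $q$ other than the accepting state $q_*$ carries one instruction of the following form:

> Increase (or decrease) counter $i$ by one and go to $q'$. If this would leave the range, do nothing and go to $q''$.

The machine starts in a state $q_0$ with all counters zero. It accepts $n$ if it reaches $q_*$.

Every set $A$ as in Theorem 1 is accepted by such a machine. Indeed, $A$ is decidable in logarithmic space on unary input. Logarithmic-space languages are recognized by deterministic two-way multihead finite automata [Ha], and on unary input a head is a bounded counter.

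**Proposition 2.1.** *If a bounded counter machine accepts $A$, then the indicator function of $A$ lies in $\mathcal R$.*

*Proof.* Use the module $(P_n\otimes I_n)^{\otimes k}$. Write $u_i,v_i$ for the arrows on the $i$th copy of $P_n$, and $\bar u_i,\bar v_i$ for those on the $i$th copy of $I_n$. The space
$$C=(P_n^1\otimes I_n^0)^{\otimes k}$$
has a basis $|a,b\rangle$ with $a,b\in\{0,\dots,n\}^k$. Put $U=\bigoplus_q Cq$, with one summand for each state, and grade $U$ by $a-b\in\mathbb Z^k$. The degree-zero basis vectors are the configurations of the machine.

Let $C_i$ be obtained from $C$ by replacing the $i$th factor $P^1_n$ by $P_n^0$. Define
$$E_i=\{(u_ix,v_iy):x,y\in C_i,\ \bar u_ix=\bar v_iy\}\subset C\oplus C.$$
Suppressing the other counters, $E_i$ is spanned by
$$(|a,b\rangle,|a+1,b+1\rangle),\qquad(|a,n\rangle,0),\qquad(0,|a+1,0\rangle),$$
where $0\le a,b<n$. These vectors are homogeneous, and those of the last two kinds have nonzero degree.

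Let $R\subset U$ be the sum of $Cq_*$ and the following subspaces. An increase at $q$ contributes
$$\{xq+yq':(x,y)\in E_i\}+\{xq+xq'':x\in C,\ \bar u_ix=0\}.$$
A decrease at $q$ contributes
$$\{yq+xq':(x,y)\in E_i\}+\{xq+xq'':x\in C,\ \bar v_ix=0\}.$$
Then $R$ is definable and graded. Its degree-zero part is spanned by the accepting configurations and the sums $c+c'$, where $c'$ is the successor of $c$.

The initial configuration $c_0$ lies in $R$ exactly when the machine accepts. If it accepts, add up the steps of the run. Otherwise, use the functional equal to $1$ on the configurations that never lead to acceptance and to $0$ on the others. It vanishes on the degree-zero part of $R$ but not on $c_0$.

Finally, let $Z$ be spanned by the vectors $|a,0\rangle q_0$, and let $Z'$ be spanned by those with $a\ne0$. Both are definable: $Z$ comes from the common kernel of the $\bar v_j$ in $C$, and $Z'$ from the images under the $v_i$ of the common kernels in the $C_i$. We have $Z=Z'\oplus\langle c_0\rangle$, and $Z'$ is graded with no part in degree zero. Hence
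$$\mathbf 1_A(n)=\dim Z-\dim Z'-\dim(R+Z)+\dim(R+Z').\qquad\square$$

## 3. The algebras and type $D$ structures

### 3.1. Ports

We use the following facts from [Za]. An arc diagram has an algebra, which is a direct sum over the number of strands, here called the *weight*. Disjoint union corresponds to tensor product. A bordered sutured manifold has a type $D$ structure $\widehat{BSD}$ and an $A_\infty$-module $\widehat{BSA}$, and their box tensor product computes the sutured Floer complex of a gluing. More generally, gluing cobordisms corresponds to tensoring bimodules, and the identity cobordism gives the identity bimodule [Za, Theorems 1 and 2].

We need two arc diagrams, each with two matched pairs. We call them *ports*.

- A *wire* has one interval with two points, matched to the points of two further intervals with one point each. It parametrizes a disc. Its weight-one algebra is the path algebra $\mathcal W$ of a single arrow $f:0\to1$.
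- A *Kronecker port* has two intervals with two points each, matched in order. It parametrizes an annulus. Its weight-one algebra is $\mathcal K$.

In weights zero and two, both algebras are $\mathbb F$. Each port is isomorphic to its orientation reversal, so two ports of the same kind can be glued.

We draw a type $D$ structure as a directed graph, with generators labeled by idempotents and arrows labeled by algebra elements. We write $[a]$ for two generators joined by one arrow labeled $a$.

An *elementary* structure has one generator and no arrows. Every elementary structure is the invariant of a manifold. To see this, thicken the arc diagram and plumb on a $\beta$-circle across each $\alpha$-arc that is to be occupied.

### 3.2. Gluing

Given $E$ and $E'$, and a matching between some ports of $E$ and some ports of $E'$, put
$$E\circ E'=E\boxtimes\widehat{BSAA}(\mathrm{Id})\boxtimes E'.$$
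The sums involved are finite, because our quivers have no oriented cycles. The operation is additive and respects homotopy equivalence. The pairing theorem gives
$$\widehat{BSD}(Y\cup Y')\simeq\widehat{BSD}(Y)\circ\widehat{BSD}(Y'),\qquad E\circ\widehat{BSDD}(\mathrm{Id})\simeq E.\tag{3.1}$$

The standard diagram of the identity has one octagon for each elementary chord; compare [LOT2]. So the weight-one parts of $\widehat{BSDD}(\mathrm{Id})$ are
$$\mathbb I_{\mathcal W}=[f'f],\qquad\mathbb I_{\mathcal K}=[u'u+v'v].$$
For several ports, $\mathbb I$ denotes the external tensor product of these.

**Definition 3.1.** A type $D$ structure $E$ is *constructible* if there are finitely many bordered sutured manifolds $Y_i,Y_j'$, with the same ports as $E$, such that
$$E\oplus\bigoplus_i\widehat{BSD}(Y_i)\simeq\bigoplus_j\widehat{BSD}(Y'_j).$$

**Lemma 3.2.** *Constructible structures are closed under direct sum, removal of a constructible summand, external tensor product, the operation $\circ$, and passage to the weight-one summand at a port.*

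*Proof.* The first four claims follow from additivity and (3.1). For the last, consider the summand of weight zero or two at a port. The algebra there is $\mathbb F$. So this summand is the external tensor product of an elementary structure with $E\circ E'$, for a suitable elementary $E'$. Both extreme summands are therefore constructible, and we remove them. $\square$

From now on all ports have weight one.

### 3.3. Allowed functors

View a tensor product $\mathcal A$ of copies of $\mathcal W$ and $\mathcal K$ as a linear category whose objects are the vertices of a cube. Let $\psi:\mathcal A\to\mathcal B$ be a linear functor between two such categories, which may send some objects to zero. It induces an operation $\psi_*$ on type $D$ structures: discard the generators sent to zero and apply $\psi$ to the remaining labels. This operation preserves homotopy equivalence.

Call $\psi$ *allowed* if $(\psi\otimes\mathrm{id})_*$ preserves constructibility, whatever other ports are present. Compositions and tensor products of allowed functors are allowed.

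**Lemma 3.3.** *If the kernel $(\mathrm{id}\otimes\psi)_*\mathbb I_{\mathcal A}$ is constructible, then $\psi$ is allowed.*

*Proof.* Relabeling at one set of ports commutes with gluing along another. By (3.1),
$$E\circ(\mathrm{id}\otimes\psi)_*\mathbb I_{\mathcal A}=\psi_*(E\circ\mathbb I_{\mathcal A})\simeq\psi_*E.$$
Now apply Lemma 3.2. $\square$

## 4. The gate modules

The aim of this section is to show that the mapping cone of every matrix over $\mathcal K^{\otimes\ell}$ is constructible.

### 4.1. Diagrams made of polygons

Start with oriented polygons whose sides are labeled alternately $\alpha$ and $\beta$. A corner is *initial* if the oriented boundary passes there from $\beta$ to $\alpha$, and *terminal* otherwise. We glue some sides in pairs and call the other sides *free*. We also identify some pairs of corners of the same kind, as opposite quadrants of a crossing.

Thicken the result to an oriented surface $\Sigma$ in which every vertex is a transverse crossing. The sides join up into $\alpha$- and $\beta$-curves. Close each $\beta$-arc by attaching a band to $\Sigma$.

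To cut a *notch* in a free $\alpha$-side, push the middle of that side out through $\partial\Sigma$, so that its polygon meets $\partial\Sigma$ in a Reeb chord. An $\alpha$-arc with one notch becomes a wire. An $\alpha$-circle with two notches becomes a Kronecker port, provided the two polygons lie on opposite sides of the circle.

In our examples every polygon has a free side of each kind, which gives the homological independence required of a bordered sutured diagram. All other regions touch the sutured boundary, so domains are combinations of the polygons. A weight-one generator has one point on each original $\alpha$-curve and on each $\beta$-curve. A domain from $\mathbf x$ to $\mathbf y$ satisfies, at each vertex $p$,
$$\sum(\text{multiplicities at initial corners})-\sum(\text{multiplicities at terminal corners})=\mathbf 1_{p\in\mathbf x}-\mathbf 1_{p\in\mathbf y}.\tag{4.1}$$

We will use (4.1) to list all nonnegative domains. The same calculations show that the diagrams are admissible. An embedded polygon with convex corners, missing the stationary points of the generator, has a unique holomorphic representative. It contributes the product of its chords to the differential, as in [DLM, §7.2].

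### 4.2. Zigzags

**Lemma 4.1.** *Let $E$ have $m\geq1$ ports and monomial labels, with each chord occurring in exactly one label. Suppose that either its graph is one arrow and its ports are wires, or its graph is a cycle of alternately oriented arrows and its ports are Kronecker ports. Then $E$ is constructible.*

*Proof.* For each arrow $s\to t$, take a $2m$-gon with vertices
$$p_{1,s},\ p_{1,t},\ p_{2,s},\ p_{2,t},\ \dots,\ p_{m,s},\ p_{m,t}$$
in this order. Put the side from $p_{i,s}$ to $p_{i,t}$ on $\alpha_i$, and the next side on $\beta_i$. Identify vertices with the same name. Each $\alpha_i$ and $\beta_i$ is then a copy of the graph. Notch $\alpha_i$ at the arrows carrying a chord of the $i$th port.

In the case of a cycle, the idempotents force the two notched arrows to point in opposite directions around it. Their polygons therefore lie on opposite sides of $\alpha_i$, as required.

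Suppose a nonnegative domain from $\mathbf x$ contains the polygon of $s\to t$. By (4.1), $\mathbf x=\{p_{1,s},\dots,p_{m,s}\}$, and the domain consists of that polygon alone. So the weight-one invariant is the sum of $E$ and elementary structures. Apply Lemma 3.2. $\square$

### 4.3. Two L-shaped diagrams

The category $\mathcal W^{\otimes m}$ is the linearization of the poset $\{0,1\}^m$. Hence monotone maps between cubes define functors.

**Proposition 4.2.** *Every monotone map $\{0,1\}^m\to\{0,1\}^{m'}$ is allowed. So is the functor that discards the vertices outside an order-convex subset of a cube.*

*Proof.* Monotone maps are generated by permuting coordinates, adjoining a constant, erasing a coordinate, copying a coordinate, and taking the maximum or minimum of two coordinates. Permutations rename ports. The kernels of the next three operations are an elementary structure, $[f']$, and $[f'f_1f_2]$. These are constructible by Lemma 4.1.

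For the maximum, use the three squares
$$Q=[0,1]^2,\qquad H=[1,2]\times[0,1],\qquad V=[0,1]\times[1,2].$$
The horizontal lines are $\alpha$-curves and the vertical lines are $\beta$-curves. Notch the bottom of $Q$ with $f$, the top of $H$ with $f_1'$, and the top of $V$ with $f_2'$. There are four generators:
$$a=\{(0,0),(2,1),(1,2)\},\qquad b_1=\{(2,0),(0,1),(1,2)\},$$
$$b_2=\{(1,0),(2,1),(0,2)\},\qquad c=\{(2,0),(1,1),(0,2)\}.$$
The rectangles $Q+H$, $Q+V$, $V$ and $H$ give
$$a\xrightarrow{f_1'f}b_1,\qquad a\xrightarrow{f_2'f}b_2,\qquad b_1\xrightarrow{f_2'}c,\qquad b_2\xrightarrow{f_1'}c.$$
The only other nonzero nonnegative domain is $Q+H+V$, which has index two. This is the kernel of the maximum. Reversing the orientation of the diagram gives the kernel of the minimum.

Discarding one vertex of a wire has an elementary kernel. To restrict to an upward or downward closed subset, append the monotone coordinate that detects it and discard one value of that coordinate. An order-convex subset is an intersection of two such subsets. $\square$

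The next diagram connects the two kinds of ports.

**Proposition 4.3.** *The fold $\mathcal K\to\mathcal W$, which sends both $u$ and $v$ to $f$, is allowed.*

*Proof.* We must construct $[(u+v)f]$. Take the L-shape above and identify its corners $(2,1)$ and $(1,2)$, as opposite quadrants at a point $q$. Name the vertices as follows.

```
  y2 +-------+ q
     |   V   |
  y1 +-------r-------+ q
     |   Q   |   H   |
   p +-------+-------+
             x1      x2
```

Take a second copy, marked with hats. Glue the bottom of $H$ to the bottom of $\hat H$ by a half-turn, and the left side of $V$ to the left side of $\hat V$ by a half-turn. Thus $\hat x_1=x_2$, $\hat x_2=x_1$, $\hat y_1=y_2$ and $\hat y_2=y_1$. The curves pass through the following points, in order:
$$\alpha_1:\ p,x_1,x_2,\hat p;\qquad\alpha_2:\ y_1,r,q,y_2,\hat r,\hat q;$$
$$\beta_1:\ p,y_1,y_2,\hat p;\qquad\beta_2:\ x_1,r,q,x_2,\hat r,\hat q.$$
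Here $\alpha_2$ and $\beta_2$ are circles. Notch the bottom of $Q$ with $f$, the top of $H$ with $u$, and the top of $V$ with $v$.

There are twelve generators. Eight consist of $p$ or $\hat p$ together with one of $r,q,\hat r,\hat q$. The other four are the pairs $\{x_i,y_j\}$.

Consider a nonnegative domain from $\mathbf x$, with multiplicities $n_Q,n_H$, and so on. The left side of (4.1) takes these values:

| $p$ | $q$ | $r$ | $x_1$ | $y_1$ |
|---|---|---|---|---|
| $n_Q$ | $n_H+n_V$ | $n_Q-n_H-n_V$ | $n_H-n_Q-n_{\hat H}$ | $n_V-n_Q-n_{\hat V}$ |

The same holds with hats interchanged. Suppose the domain contains an unhatted square. Then $\mathbf x$ contains $q$ or $r$. It cannot also contain $\hat q$, so $n_{\hat H}=n_{\hat V}=0$. Nor can it contain $\hat r$, so $n_{\hat Q}=0$. If $n_Q=0$, then $\mathbf x$ contains $q$ together with $x_1$ or $y_1$, which is impossible. Hence the domain is $Q$, $Q+H$ or $Q+V$.

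These three rectangles and their hatted versions give
$$\begin{aligned}\delta\{p,q\}&=uf\,\{x_2,y_1\}+vf\,\{x_1,y_2\},&\delta\{p,r\}&=f\,\{x_1,y_1\},\\ \delta\{\hat p,\hat q\}&=\{x_2,y_1\}+\{x_1,y_2\},&\delta\{\hat p,\hat r\}&=\{x_2,y_2\}.\end{aligned}$$
After cancellation, the left column is $[(u+v)f]$. The right column is homotopy equivalent to the product of $[f]$ with an elementary structure, and the four remaining generators are isolated. Remove these constructible summands. $\square$

### 4.4. Arbitrary matrices

The six nonconstant vertices of $\{0,1\}^3$ form a hexagon. It is the union of the two zigzags
$$100<110>010<011,\qquad 100<101>001<011.\tag{4.2}$$
Define $\psi:\mathcal W^{\otimes3}\to\mathcal K$ as follows. Discard $000$ and $111$, send $100$ to the vertex $0$, and send the other five vertices to $1$. Send the arrow $100\to110$ to $u$, the arrow $100\to101$ to $v$, and the other four sides of the hexagon to the identity.

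**Lemma 4.4.** *The functor $\psi$ is allowed.*

*Proof.* Its kernel is a hexagon with successive labels $f_2'u,\ f_1',\ f_3',\ f_2',\ f_1',\ f_3'v$. This is obtained by three folds from the hexagon with labels $u_2u,\ u_1,\ u_3,\ v_2,\ v_1,\ v_3v$. The latter is constructible by Lemma 4.1. $\square$

**Proposition 4.5.** *The mapping cone of every matrix $\Phi$ over $\mathcal K^{\otimes\ell}$ is constructible.*

*Proof.* Draw $\Phi$ as a bipartite graph, with one edge $e:s\to t$ for each monomial in each entry. We first embed a subdivision of this graph in a cube.

Take a ground set consisting of the vertices, a symbol $*$, and two symbols $e,\bar e$ for each edge. Let $B$ be the set of all the $\bar e$, and put $B_e=B\setminus\{\bar e\}$. Replace $e$ by the zigzag
$$\begin{aligned}B\cup\{s\}&\subset B\cup\{s,e\}\supset B\cup\{e\}\subset B\cup\{e,*\}\\&\supset B_e\cup\{e,*\}\subset B_e\cup\{e,*,t\}\supset B_e\cup\{*,t\}\subset B\cup\{*,t\}.\end{aligned}$$
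Let $G$ be the collection of all these sets, including $B\cup\{s\}$ and $B\cup\{*,t\}$ for isolated sources and sinks. It lies in two consecutive levels of the cube, so it is order-convex. The only inclusions among its members are the displayed ones.

An external tensor power of $[f]$ has one generator for each vertex of the cube and one arrow for each edge. By Proposition 4.2, its restriction to $G$ is constructible.

For each $i\le\ell$, define a monotone map from $G$ to the hexagon. Send an original vertex to $100$ or $011$, according to whether its $i$th idempotent is $0$ or $1$. If the $i$th factor of the label of $e$ is an idempotent, make the map constant along $e$. If it is $u$ or $v$, follow the first or second zigzag in (4.2), respectively, and then stay at $011$.

Extend the resulting map $g:G\to\{0,1\}^{3\ell}$ to the whole cube by sending $x$ to the coordinatewise maximum of the $g(y)$ with $y\in G$ and $y\le x$. Apply $g_*$ and then $(\psi^{\otimes\ell})_*$. In each subdivided edge, the first arrow now carries the original monomial and the other six carry identities. Canceling the six interior generators of every edge gives the cone of $\Phi$. $\square$

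### 4.5. Twisted solid tori

Take an annulus with radial $\alpha$-arcs at angles $0$ and $\pi$. Let $u$ be the chord along the upper half of its outer boundary, and $v$ the chord along the lower half of its inner boundary. This is a Kronecker port.

Draw a spiral from the lower half of the outer boundary to the upper half of the inner boundary. Close it to a $\beta$-circle by attaching a band. The diagram is nice, so its type $A$ invariant is an ordinary module, computed by rectangles. The spiral meets the two $\alpha$-arcs alternately. Each segment crossing the upper half gives an action of $u$, and each segment crossing the lower half gives an action of $v$.

With $2n+1$ intersection points, the module is $P_n$ or $I_n$, according to the direction of the spiral. In either case the $\beta$-circle is obtained from the one for $n=0$ by $n$ Dehn twists, of the appropriate sign, about the core. So these bordered sutured manifolds form twist families.

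**Proposition 4.6.** *Every function in $\mathcal R$ is a rational linear combination of functions $n\mapsto\dim SFH(X(n))$, where $X$ is a twist family of sutured manifolds.*

*Proof.* A disjoint union of the diagrams just described is nice, and its module $T(n)$ is the tensor product of their modules. The complex $T(n)\boxtimes\operatorname{Cone}(\Phi)$ is the cone of $\Phi(n)$. By Proposition 4.5 and the pairing theorem, the dimension of its homology is an integer combination of the required functions. The same holds for the zero matrix of the same shape. The difference between the two dimensions is $2\operatorname{rank}\Phi(n)$. $\square$

## 5. From sutured manifolds to closed manifolds

This section is devoted to the following statement.

**Proposition 5.1.** *For every sutured manifold $X$ there are closed manifolds $Y_j$, each containing a copy of $X$, and rationals $a_j$ with*
$$\dim SFH(X)=\sum_j a_j\dim\widehat{HF}(Y_j).$$
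*The identity remains true if any Dehn surgery in the interior of $X$ is performed on all its terms.*

The usual closure constructions recover $SFH(X)$ from extremal spin$^c$ structures only. The work here is to use total dimensions.

### 5.1. Decompositions

For a sutured manifold $(M,\gamma)$ with $|\gamma|$ sutures, put
$$\rho(M)=2^{-|\gamma|/2}\dim SFH(M,\gamma).$$
Recall that $\dim SFH$ is unchanged by attaching product 1-handles and by interchanging $R_+$ and $R_-$. A solid torus with four longitudinal sutures has $\dim SFH=2$. A solid torus with two sutures, each winding $m$ times longitudinally, has $\dim SFH=m$ [Ju1, Ju2].

**Lemma 5.2.** *Let $c\subset R(\gamma)$ be a simple closed curve that is nonzero in $H_1(R(\gamma))$. Adding two sutures parallel to $c$ does not change $\rho$.*

*Proof.* Let $F$ be the component of $R(\gamma)$ containing $c$, perturbed so that each boundary circle crosses $\gamma$ twice. Split off a collar $F\times I$ as a bordered sutured manifold. After interchanging $R_\pm$ if necessary, the collar has a Heegaard diagram with no closed curves. Its type $A$ invariant is therefore $\mathbb F$, in weight zero.

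The weight is determined by $\chi(R_+)-\chi(R_-)$, so it is unchanged by the new sutures. The algebra in weight zero is $\mathbb F$. By the pairing theorem, the new sutures multiply $\dim SFH$ by a number that depends only on $(F,c)$.

To find this number, take $M$ to be the product $F\times I$. Every component of $F\setminus c$ meets $\partial F$. So product discs disjoint from $c$ reduce the modified manifold to a solid torus with four longitudinal sutures. The factor is $2$. $\square$

Say that a surface $S\subset M$ has *buffered boundary* if the components of $\partial S$ have disjoint annular neighborhoods, each containing two parallel sutures on either side of the curve. Write $M_S$ for the decomposition of $M$ along $S$. When the boundary is buffered, $M_S$ has one new suture for each component of $\partial S$.

**Lemma 5.3.** *If $S$ is an annulus with buffered boundary, then $\dim SFH(M)=\dim SFH(M_S)$. If $S$ is a pair of pants with buffered boundary, or a disc meeting $\gamma$ in four points, then*
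$$\dim SFH(M)=\dim SFH(M_S)+\dim SFH(M_{-S}).$$

*Proof.* If $M$ has an unbalanced component, all terms vanish. Otherwise, attach product 1-handles so that each component has connected boundary. In a buffer we attach them only to the outer sutures. Then $M$ is strongly balanced, and each closed curve of $\partial S$ in $R(\gamma)$ is still the core of its own annular component. So $S$ and $-S$ are nice in Juhász's sense.

Fix a trivialization $t$ of the plane field on $\partial M$, and put
$$c(S,t)=\chi(S)-\tfrac12|\partial S\cap\gamma|-r(S,t).$$
Here the rotation number $r(S,t)$ changes sign with the orientation of $S$. Juhász proved that $SFH(M,\mathfrak s)=0$ when $\langle c_1(\mathfrak s,t),[S]\rangle<c(S,t)$ [Ju2, Adjunction Inequality]. He also proved that the summands where equality holds add up to $SFH(M_S)$ [Ju1, Theorem 1.3 and Lemmas 3.9–3.10].

Applying this to both orientations, the nonzero summands satisfy
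$$c(S,t)\le\langle c_1(\mathfrak s,t),[S]\rangle\le-c(-S,t).$$
The middle term has the same parity as $c(S,t)$, since both are relative Euler numbers of plane fields along $S$ that agree on $\partial S$. The interval has length $0$ for the annulus and length $2$ in the other cases. $\square$

### 5.2. Reduction to torus boundary

**Lemma 5.4.** *Proposition 5.1 holds with the $\widehat{HF}(Y_j)$ replaced by groups $SFH(N_j)$, where each $\partial N_j$ is one torus with two essential sutures.*

*Proof.* We may assume $X$ is balanced. After attaching product 1-handles, $X$ is connected and both $R_\pm$ are copies of a connected surface $R$ of genus $k\ge1$ with two boundary circles. Choose a pants decomposition $\mathcal P=(P_1,\dots,P_{2k})$ in which $P_i$ is adjacent to $P_{i+1}$ and every curve is nonzero in $H_1(R)$. For example, take a chain of twice-punctured tori and cut each into two pants along two nonseparating curves.

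*Transfer matrices.* Let $W$ be $X$ or $R\times I$, with pants decompositions of its bottom and top. Given signs $\epsilon$ on the bottom pants and $\epsilon'$ on the top pants, define sutures as follows. A bottom pair of pants lies in $R_-$ when its sign is positive, and a top pair lies in $R_+$ when its sign is positive. Negative signs mean the opposite. Along each decomposition curve and each vertical annulus, place many parallel sutures, with the parity this requires.

By Lemma 5.2, the value $w(\epsilon,\epsilon')$ of $\rho$ does not depend on how many sutures we use. We regard $w$ as a matrix. For $W=X$, with $\mathcal P$ on both sides, the same lemma gives
$$w_X(+,+)+w_X(-,-)=2\rho(X)=\dim SFH(X),\tag{5.1}$$
where $+$ and $-$ denote the constant sign functions.

Glue such cobordisms $W_1,\dots,W_m$ in a cycle, with matching pants decompositions. Remove a neighborhood of every interior decomposition curve in every interface. The resulting manifold $N$ has toroidal boundary. Give it enough sutures, parallel to the boundaries of the pants, that all these boundaries have disjoint buffers. Applying Lemma 5.3 to each of the $2km$ pairs of pants gives
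$$\rho(N)=2^{3km}\operatorname{tr}(w_1\cdots w_m).\tag{5.2}$$

*Isolating the constant signs.* Let $c_i$ be a curve between $P_i$ and $P_{i+1}$, and let $S_i$ be the four-holed sphere obtained by gluing these pants along $c_i$. Replace $c_i$ by a curve $c_i'\subset S_i$ meeting it twice, and call the new decomposition $\mathcal P_i$.

We compute the matrix of $R\times I$ from $\mathcal P$ to $\mathcal P_i$. By Lemma 5.3, cutting along the vertical annuli over the other curves changes $\rho$ by a fixed power of $2$. A piece $P_j\times I$ is unbalanced unless its two signs agree, and then it contributes $2^{-3/2}$. The piece $S_i\times I$ is unbalanced unless its top and bottom signs have the same sum. If all four signs agree, it contributes $1/4$.

In the four remaining cases, the signs differ across both $c_i$ and $c_i'$. The four boundary circles of $S_i$ realize all four choices of a side of $c_i$ and a side of $c_i'$. Hence exactly two vertical annuli carry an odd number of sutures. Lemma 5.2 reduces the piece to one with four sutures, so it contributes $d/4$ for an integer $d$. This integer is the same in the four cases. Indeed, the Klein four-group of involutions of $S_i$ preserves both curves up to isotopy and permutes the cases transitively.

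Up to a power of $2$, the matrix is therefore the identity on the other signs, tensored with
$$\begin{pmatrix}1&0&0&0\\0&d&d&0\\0&d&d&0\\0&0&0&1\end{pmatrix}$$
in the basis $++,+-,-+,--$. The matrix from $\mathcal P_i$ back to $\mathcal P$ has the same form, with an integer $d'$.

Their normalized product is the identity where $\epsilon_i=\epsilon_{i+1}$. On the complementary summand it is diagonalizable, with eigenvalues $0$ and $4dd'$, neither of which is $1$. Hence the coordinate projection $\Pi_i$ onto the signs with $\epsilon_i=\epsilon_{i+1}$ is a rational polynomial in this product. By (5.1),
$$\dim SFH(X)=\operatorname{tr}(w_X\Pi_1\cdots\Pi_{2k-1}).$$
Expanding and using (5.2) expresses this through manifolds with toroidal boundary.

*Joining the tori.* If $N$ has two boundary tori, identify an annulus parallel to the sutures in one with such an annulus in the other. Put parallel sutures on the new torus. By Lemmas 5.2 and 5.3, this doubles $\rho$. Repeat until one torus remains, and reduce to two sutures.

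None of these constructions or coefficients depends on the interior of $X$. $\square$

### 5.3. Closing the last torus

The next estimate uses the standard large surgery argument; compare [OS2, Corollary 4.5] and [AN].

**Lemma 5.5.** *Let $J$ be a knot in a closed manifold $Y$, with a genus-one Seifert surface $S$. Let $t$ be the dimension of $SFH$ of the sutured complement of $S$. Then*
$$|\dim\widehat{HF}(Y_1(J))-2t|\le3\dim\widehat{HF}(Y).$$

*Proof.* The knot Floer homology of $J$ vanishes in Alexander gradings greater than $1$, and has dimension $t$ in grading $1$ [OS2, Theorem 5.1], [Ju1, Theorem 1.5]. Fix $\mathfrak s\in\operatorname{Spin}^c(Y)$ and let $C=CFK^\infty(Y,J,\mathfrak s)$. There is a short exact sequence
$$0\to C\{i<0,\ j\ge0\}\to C\{\max(i,j)\ge0\}\to C\{i\ge0\}\to0.$$
The last term computes $HF^+(Y,\mathfrak s)$. For large $p$, the middle term computes $HF^+(Y_p(J),\mathfrak s_0)$ as an $\mathbb F[U]$-module, where $\mathfrak s_0$ is the structure with label $0$ over $\mathfrak s$ [OS2, Theorem 4.4].

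In the first term, only the filtration level $(-1,0)$ has homology. So its homology is $\widehat{HFK}(Y,J,\mathfrak s,1)$, and $U$ acts on it by zero. Taking cones of $U$ shows that $\dim\widehat{HF}(Y_p(J),\mathfrak s_0)$ differs from $2\dim\widehat{HFK}(Y,J,\mathfrak s,1)$ by at most $\dim\widehat{HF}(Y,\mathfrak s)$.

The integer surgery triangle relates $\widehat{HF}(Y,\mathfrak s)$, $\widehat{HF}(Y_p(J),\mathfrak s_0)$, and the sum of the groups $\widehat{HF}(Y_0(J),\mathfrak t)$ over extensions $\mathfrak t$ of $\mathfrak s$ with $\langle c_1(\mathfrak t),[\hat S]\rangle\equiv0\pmod{2p}$. See [OS1, Theorem 9.19] and [AN, §2.1]. Since the capped surface $\hat S$ is a torus, only structures with $\langle c_1(\mathfrak t),[\hat S]\rangle=0$ have nonzero homology. Summing over the finitely many relevant $\mathfrak s$ gives
$$|\dim\widehat{HF}(Y_0(J))-2t|\le2\dim\widehat{HF}(Y).$$
The exact triangle for $Y$, $Y_0(J)$ and $Y_1(J)$ finishes the proof. $\square$

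Let $K_m$ be the twist knot with Alexander polynomial $-mT+(2m+1)-mT^{-1}$, and let $E_m$ be its exterior. Thus $K_1$ is the figure-eight knot and $K_2$ is the stevedore knot.

**Lemma 5.6.** *Let $\partial N$ be a torus with two essential sutures of slope $\sigma$. Glue $E_m$ to $N$ so that its meridian goes to $\sigma$ and its longitude to a fixed dual slope. Then*
$$2\dim SFH(N)=\dim\widehat{HF}(N\cup E_2)-\dim\widehat{HF}(N\cup E_1).$$

*Proof.* Put $g(m)=\dim\widehat{HF}(N\cup E_m)$. The knot $K_m$ is alternating with signature zero, so its knot Floer complex is the sum of one generator and $m$ squares [Pe]. By [LOT1, Theorem 11.26], $\widehat{CFD}(E_m)$ is the sum of a fixed structure and $m$ copies of another. So $g(m)$ is an affine function of $m\ge1$. It remains to find its slope.

Draw the Borromean rings as the boundary $J$ of a plumbing $S$ of two unknotted, untwisted annuli, together with meridians $B,B'$ of the two bands. Surgery with coefficients $1$ on $J$ and $-1/m$ on $B'$ turns $B$ into $K_m$; this fixes its chirality.

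Replace a neighborhood of $B$ by $N$, using the given gluing, and perform only the surgery on $B'$. The resulting manifold $Y$ does not depend on $m$, because $B\cup B'$ is an unlink. We have $Y_1(J)=N\cup E_m$.

The plumbing sphere meets the complement of $S$ in a disc that crosses the suture four times. One decomposition along this disc gives the complements of the two annuli. These are $N$ and a solid torus whose two sutures wind $m$ times. The opposite decomposition has unbalanced components. By Lemma 5.3, the complement of $S$ has $\dim SFH=m\dim SFH(N)$.

Lemma 5.5 now shows that $g(m)-2m\dim SFH(N)$ is bounded, which gives the slope. $\square$

*Proof of Proposition 5.1.* Apply Lemma 5.6 to each term supplied by Lemma 5.4. Both constructions take place outside $X$. $\square$

## 6. Proofs of the main theorems

*Proof of Theorem 1.* By Proposition 2.1, the indicator function of $A$ lies in $\mathcal R$. Proposition 4.6 expresses it through sutured twist families, and Proposition 5.1 replaces these by closed twist families. Each step is an explicit finite construction. The integers $d,d'$ in Lemma 5.4 are absolute constants. $\square$

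*Proof of Theorem 2.* Let $A$ be the set of binary codes of true quantified Boolean formulas. It is PSPACE-complete and decidable in linear space. Let $Y_1,\dots,Y_s$ be the families given by Theorem 1.

Present each $Y_j$ by surgery on a link in $S^3$, and add its twisting curves to that link. A twisting curve with framing $k$ has slope $k\pm1/n$ in $Y_j(n)$. Let $L$ be the split union of these $s$ links. Filling the other $s-1$ sublinks trivially shows that $\dim\widehat{HF}(Y_j(n))$ is a value of $h_L$, at slopes computable from $n$ in polynomial time. So $s$ values of $h_L$ decide membership in $A$.

For the upper bound, fix any link $L$. Join the boundary tori of its exterior by a tree and remove a neighborhood of the tree. View the result as a bordered sutured manifold with one punctured torus for each component of $L$. Choose its sutures so that filling gives $S^3_r(L)$ minus a ball, with one suture. A nice diagram provides a fixed finite differential module for it.

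The type $D$ structure of a solid torus of slope $p/q$ has $|p|+|q|$ generators, and its arrows are read from a straight line in the torus [HRW]. So for slopes of total bit length $b$, the pairing theorem gives a complex of dimension $2^{O(b)}$ whose entries are computable in polynomial space. The rank of an $M\times M$ matrix over $\mathbb F$ is computable in space polynomial in $\log M$, by the parallel algorithm of [Mu]. Recomputing entries as needed gives the bound. $\square$

*Proof of Corollary 3.* For (1), apply Theorem 1 to the primes. A linear combination of linearly recurrent sequences is linearly recurrent. A linearly recurrent sequence of zeros and ones is eventually periodic, and the indicator function of the primes is not. So one of the families has the required property.

For (2), given a Turing machine, let $A$ consist of those $n$ for which it halts on empty input within $\lfloor\log_2n\rfloor$ steps. Theorem 1 effectively produces a combination that vanishes identically exactly when the machine never halts.

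For (3), place the framed link of each family from the proof of Theorem 2 on a Heegaard surface, with the surface framing. Stabilize to a common genus. The surgeries then change the gluing maps by $\pm n$th powers of Dehn twists. $\square$

## 7. Homology spheres and triangulation size

Our construction does not control the first Betti number. It would be interesting to know whether Theorem 1 holds for families of integer homology spheres.

The hardness in Theorem 2 is measured against the binary length of the slopes. The slopes we use have large partial quotients, so the theorem does not give hardness in terms of the size of a triangulation. One could try to obtain this for a fixed link by storing the counters on curves whose slopes have bounded partial quotients, in place of the spirals of Section 4.5.
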